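\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent{\it Proof: }}{\hfill\rule{1.2ex}{1.2ex}\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}

\title{Adding Instead of Multiplying - General Secret Sharing with Shares of $2^{0.344n}$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every access structure on $n$ parties has a perfect secret sharing scheme for a one-bit secret with shares of $O(2^{0.344n})$ bits. The best previous bound was $2^{0.496n+o(n)}$, and linear schemes need $2^{n/2-o(n)}$ bits. The scheme rests on a combinatorial object, the agreement grid, which describes how two nested sets can agree on a set that lies between them. We prove that grids can be turned into shares at a cost that is the sum, rather than the product, of their height and their width. Moreover, the height counts only the possibilities that occur inside one unauthorized set. The construction uses bits and low degree polynomials modulo a fixed power of two.
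\end{abstract}

\section{Introduction}

Secret sharing is the basic tool for distributing trust. A dealer gives a share to each of $n$ parties, so that the authorized sets of parties can recover a secret while all other sets learn nothing about it. For threshold structures the shares can be very short \cite{Blakley,Shamir}. Any monotone family of authorized sets can be realized as well \cite{ISN}, but it is not known how long the shares must then be. The lower bound of $\Omega(n/\log n)$ in \cite{Csirmaz} was recently raised to $\Omega(n)$ \cite{Williamson}, whereas all general upper bounds are exponential. This work is about the upper bound.

For three decades the best schemes had shares of $2^{n-o(n)}$ bits. Liu and Vaikuntanathan \cite{LV} were the first to lower the exponent, to $0.994$. It was then reduced to $0.892$ \cite{ABFNP}, to $0.637$ \cite{ABNP} and to $0.585$ \cite{AN}. These schemes are built from the protocols for conditional disclosure of secrets (CDS) of Liu, Vaikuntanathan and Wee \cite{LVW17,LVW18}, which evaluate an arbitrary condition at subexponential cost. A CDS protocol is safe only if the adversary holds a single input. An unauthorized set, however, can pose as any one of its subsets. The exponential part of the cost is spent on hashing and covering arguments that keep these subsets apart.

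A different route was found by Nir \cite{Nir}, who gave a linear scheme with shares of at most $2^{\lceil n/2\rceil-1}+1$ bits. By a counting argument, this exponent is optimal for linear schemes. Combining a variant of this scheme with that of \cite{ABNP}, he also obtained shares of $2^{0.496n+o(n)}$ bits, which to our knowledge is the best published bound.

The two routes save in different ways. The exponent $1/2$ arises when the parties are split into two halves whose costs add. CDS protocols make it unnecessary to list all subsets of the parties. Applying one method to the output of the other multiplies their costs, and choosing the better of the two gains little. This leads to the following question: \emph{can a single scheme collect both savings?}

We show that it can. An authorized set $X$ is never contained in an unauthorized set $Y$. Nevertheless, it is useful to ask what would happen if it were. Suppose that each of the two sets makes one short announcement, and that whenever $X\subseteq Y$ the announcements allow them to agree on a set $S$ with $X\subseteq S\subseteq Y$. The set $S$ would be both authorized and unauthorized. Our construction converts this contradiction into a scheme, according to the following rule. \emph{The share size is the number of announcements of the large set, plus the number of announcements that can be made by the subsets of any one large set.}

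Several ingredients come from earlier work. Dividing the parties into blocks and hashing their subsets follows \cite{LV,ABNP}, and covering families are used to change the density of a set as in \cite{AN}. Adding the costs of two sides is the idea of \cite{Nir}. The algebra descends from the CDS protocols of \cite{LVW17,LVW18} and the retrieval scheme of Dvir and Gopi \cite{DG}. It tests equality with two polynomials of low degree, in the manner of \cite{FW,BBR}. Versions of these protocols with low algebraic degree were developed in \cite{BFL}.

The main features of the proposed scheme are the following.
\begin{enumerate}
\item It applies to every access structure, with perfect correctness and perfect privacy.
\item The bound $O(2^{0.344n})$ holds for a single secret bit. No amortization is used.
\item The algebra is separated from the combinatorics. The two most obvious grids already give $3^{n/4+o(n)}$, i.e., an exponent below $0.397$.
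\item The hashing need not be free of collisions. Collisions are resolved by interpolation, at polynomial cost.
\item The proof is self-contained. Its only numerical input is a table with nine rows and a few evaluations of the entropy function.
\end{enumerate}

\section{Secret sharing model}\label{sec:model}

The parties form the set $[n]=\{1,\ldots,n\}$. An access structure is a monotone function $f:2^{[n]}\to\{0,1\}$ with $f(\emptyset)=0$. A set $X$ is authorized if $f(X)=1$ and unauthorized otherwise. A scheme is a randomized map from a secret $\sigma\in\F_2$ to $n$ shares. It is \emph{correct} for $X$ if the shares of $X$ always determine $\sigma$. It is \emph{private} for $Y$ if the shares of $Y$ have the same joint distribution for $\sigma=0$ and $\sigma=1$. It \emph{realizes} $f$ if it is correct for all authorized sets and private for all unauthorized sets. The share size is the number of bits in the longest share. Longer secrets may be shared bit by bit.

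To \emph{give} an element of a finite abelian group \emph{to a set} $S$ of parties means to write it as a sum of $|S|$ terms, uniformly at random and with fresh randomness, and to hand one term to each member of $S$. If $S$ is empty, the element is handed to every party. In a scheme that consists of such steps, the distribution of the shares of $Y$ is determined by the joint distribution of the values given to subsets of $Y$.

Logarithms are to base 2. For $u,v\ge 0$ we write
\[
H(u,v)=(u+v)\log(u+v)-u\log u-v\log v,\qquad h(u)=H(u,1-u).
\]
The function $H$ is continuous, concave and homogeneous of degree one. For integers $u,v\ge0$ with $u+v\le n$ we have $\log\binom{u+v}{u}=H(u,v)+O(\log n)$. We also use the standard inequality
\begin{equation}\label{eq:legendre}
h(\delta)-s\delta\le\log(1+2^{-s}),\qquad 0\le\delta\le1 .
\end{equation}

\section{Secret Sharing for an Arbitrary $n$ Party Access Structure}

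Our main result is the following.

\begin{theorem}\label{thm:main}
Every access structure on $n$ parties is realized by a scheme with share size $O(2^{0.344n})$.
\end{theorem}

We first describe the building block of the scheme. We then apply it in its simplest form, next to sets that miss at least a quarter of the parties, and finally to sets of every size.

\subsection{The Key to Additive Cost - The Agreement Grid}

\begin{definition}
Let $\cX$ and $\cY$ be families of subsets of a finite set $M$. A \emph{grid} for $(\cX,\cY)$ has a finite set of \emph{columns}, partitioned into nonempty \emph{groups}. Every $X\in\cX$ is assigned a \emph{name} $\nu(X)$, one group, and a \emph{label} $\ell_X(a)$ for each column $a$. Every $Y\in\cY$ \emph{marks} exactly one column in each group. Two conditions are required.
\begin{itemize}
\item[(G1)] If $a$ is in the group of $X$, then $\ell_X(a)$ is a set with $X\subseteq\ell_X(a)\subseteq M$. Otherwise $\ell_X(a)$ is a special symbol $\bot$.
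\item[(G2)] Let $Y\in\cY$ mark $a$. For the sets $X\in\cX$ with $X\subseteq Y$, the label $\ell_X(a)$ is either $\bot$ or a subset of $Y$, and it depends on $X$ only through $\nu(X)$.
\end{itemize}
The \emph{width} is the number of columns. The \emph{height} is the least positive integer $T$ such that, for each $Y\in\cY$, the sets $X\in\cX$ contained in $Y$ have at most $T$ different names.
\end{definition}

The name is the announcement of $X$, the marks are the announcement of $Y$, and the label is the set on which they agree. Note that the total number of names may be far larger than the height. Note also that a grid does not depend on the access structure.

The next theorem turns grids into shares. It is proved in Section~\ref{sec:shares}.

\begin{theorem}\label{thm:grid}
Let $q\ge2$ be a power of two and let $k=q^2-1$. Let $[n]$ be partitioned into blocks $M_1,\ldots,M_k$, possibly empty, of size at most $m$. Suppose that $M_j$ has a grid for $(\cX_j,\cY_j)$ of height $T_j$ and width $C_j$. Then, for every access structure, there is a scheme that is
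\begin{itemize}
\item correct for every authorized $X$ with $X\cap M_j\in\cX_j$ for all $j$, and
\item private for every unauthorized $Y$ with $Y\cap M_j\in\cY_j$ for all $j$.
\end{itemize}
Its share size is at most
\[
2^{2qm}\,(m+1)^{c(q)}\,\Big(\prod_{j}T_j+\prod_jC_j\Big),
\]
where $c(q)$ depends only on $q$.
\end{theorem}

From now on $q$ is a constant. Let us say that a pair of integers $(m,y)$ \emph{admits} $(T,C)$ if the following holds. There is a family $\cY$ consisting of at least half of the $y$-subsets of an $m$-set such that, for every $x\in\{0,\ldots,m\}$, there is a grid for (all $x$-subsets, $\cY$) of height at most $T$ and width at most $C$.

\begin{lemma}\label{lem:cover}
Suppose that for each $y\in\{0,\ldots,n\}$ we have pairs $(m_j,y_j)$, $1\le j\le k$, which admit $(T_j,C_j)$ and satisfy $\sum_jm_j=n$, $\sum_jy_j=y$ and $0\le y_j\le m_j\le m$. Then every access structure is realized with share size
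\[
n^{O(1)}\,2^{2qm}\,\max_y\ \frac{\binom ny}{\prod_j\binom{m_j}{y_j}}\Big(\prod_jT_j+\prod_jC_j\Big).
\]
\end{lemma}

\begin{proof}
Fix $y$, and take disjoint sets $M_j$ of size $m_j$ with their families $\cY_j$. A bijection $\pi$ from $[n]$ to $\bigcup_jM_j$ \emph{fits} $Y$ if $\pi(Y)\cap M_j\in\cY_j$ for all $j$. A random bijection fits a given $y$-set with probability at least
\[
p=2^{-k}\prod_j\binom{m_j}{y_j}\Big/\binom ny .
\]
Since $2^n(1-p)^{\lceil n/p\rceil}<1$, there is a list of $\lceil n/p\rceil$ bijections such that every $y$-set is fitted by one of them. Join these lists over all $y$.

Write the secret as a random sum $\sigma=\sum_\pi\sigma_\pi$ over the joined list. For each $\pi$ and each vector $(x_1,\ldots,x_k)$ with $0\le x_j\le m_j$, share $\sigma_\pi$ by an independent run of Theorem~\ref{thm:grid}. In this run the parties are placed in blocks by $\pi$, and $\cX_j$ consists of all $x_j$-subsets of $M_j$. There are at most $(n+1)^k$ runs for each $\pi$, which gives the stated size.

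An authorized set recovers every $\sigma_\pi$, from the run that matches its sizes in the blocks. For an unauthorized set $Y$, choose a $\pi$ that fits it. All runs for this $\pi$ are private for $Y$, and they use independent randomness. The other runs depend only on the other terms of the sum, and these terms are jointly independent of $\sigma$.
\end{proof}

We will always choose the blocks in the following way. Let $\delta=1-y/n$ be the fraction of parties that are absent from $Y$. A \emph{layout} consists of three regions. Region $i$ has relative size $w_i\ge0$, and a fraction $\delta_i$ of it is absent, where
\[
w_1+w_2+w_3=1,\qquad w_1\delta_1+w_2\delta_2+w_3\delta_3=\delta .
\]
Since $3$ divides $k=q^2-1$, we may cut each region into $k/3$ equal blocks. We round the numbers of present and of absent parties in each block up or down, so that their totals remain $y$ and $n-y$. All blocks then have size at most $3n/k+2$.

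Suppose that each block $j$ of region $i$ admits $(2^{r_im_j+o(n)},2^{c_im_j+o(n)})$. We call
\begin{equation}\label{eq:E}
E=h(\delta)-\sum_iw_ih(\delta_i)+\max\Big\{\sum_iw_ir_i,\ \sum_iw_ic_i\Big\}
\end{equation}
the exponent of the layout. All error terms below are uniform in $\delta$, because $H$ is uniformly continuous on bounded sets. By Lemma~\ref{lem:cover}, if every $\delta$ has a layout with $E\le E^*$, then every access structure is realized with share size
\begin{equation}\label{eq:size}
2^{(E^*+6q/(q^2-1)+o(1))n}.
\end{equation}

\subsection{Two Simple Grids}

In the simplest grids only one of the two sets makes an announcement.

\begin{lemma}\label{lem:simple}
Every pair $(m,y)$ with $0\le y\le m$ admits (a) $\big(1,\binom my\big)$ and (b) $(2^y,1)$.
\end{lemma}

\begin{proof}
Let $\cY$ consist of all $y$-sets. For (a), use one name and one group. The columns are the $y$-sets $a$, the labels are $\ell_X(a)=X\cup a$, and $Y$ marks $a=Y$. In this column every $X\subseteq Y$ has the label $Y$. For (b), use one column, and let both the name and the label of $X$ be $X$. A set of size $y$ has $2^y$ subsets.
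\end{proof}

Thus a region may use grid (a), with $(r_i,c_i)=(0,h(\delta_i))$, or grid (b), with $(r_i,c_i)=(1-\delta_i,0)$.

\medskip
{\it Example:} Take one region of each kind, both with $\delta_i=\delta<1$, and choose their sizes so that the two sums in the maximum in \eqref{eq:E} are equal. By \eqref{eq:legendre},
\[
E=\frac{h(\delta)(1-\delta)}{h(\delta)+1-\delta}\le\frac{h(\delta)+1-\delta}{4}\le\frac{\log3}{4}.
\]
For $\delta=1$ we have $E=0$. As $q$ may be arbitrarily large, we obtain share size $3^{n/4+o(n)}$.

\subsection{Sets that Miss at Least a Quarter of the Parties}

In the example, the division into two regions is fixed in advance. It is better to let $X$ choose it. The set $X$ describes itself on a part $P$ where it is sparse. Outside $P$ it is dense, so that little about $Y$ remains unknown there.

\begin{lemma}\label{lem:third}
Every pair $(m,y)$ with $0\le y\le\min\{m,\,3m/4+1\}$ admits $(T,T)$, where $T=2^{0.3432m+o(m)}$.
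\end{lemma}

\begin{proof}
The proof has three steps.

\medskip
{\bf\noindent Step 1: Design the grid}

Fix $x$, and let $\alpha=x/m$. Let $\kappa\in[0,\alpha]$ and $\zeta\in[0,1-\alpha]$ be parameters, to be chosen in Step 3. Put $K=\lfloor\kappa m\rfloor$, $Z=\lfloor\zeta m\rfloor$ and $B=m-x-Z$.

A random set $P\subseteq M$ of size $K+Z$ meets a given $x$-set in exactly $K$ points with probability
\[
p=\binom{K+Z}{K}\binom{x-K+B}{B}\Big/\binom mx .
\]
By the union bound, there is a family $\cF$ of at most $\lceil(m+1)/p\rceil$ sets of size $K+Z$ such that every $x$-set $X$ has $|X\cap P|=K$ for some $P\in\cF$. Fix one such $P$ for each $X$, and let $F=M\setminus(P\cup X)$. Then $|F|=B$.

A random linear map $\Phi:\F_2^M\to\F_2^B$ is a bijection on the coordinate subspace $\F_2^F$ with probability more than $1/4$. Since $2^m(3/4)^{3m+1}<1$, there is a list of $3m+1$ maps that contains such a bijection for every $F$ of size $B$. Fix one such $\Phi$ for each $X$.

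The groups are the pairs $(P,\Phi)$, with $P\in\cF$ and $\Phi$ in the list. The columns of a group are the triples $(P,\Phi,v)$ with $v\in\F_2^B$. A set $X$ is assigned the group $(P,\Phi)$ fixed for it, and the name $(P,\Phi,X\cap P)$. Within its group its labels are
\[
\ell_X(P,\Phi,v)=X\cup(F\setminus V),
\]
where $V$ is the unique subset of $F$ with $\Phi(1_V)=v$. A set $Y$ marks, in each group $(P,\Phi)$, the column with $v=\Phi(1_{M\setminus(P\cup Y)})$.

Condition (G1) is clear. If $X\subseteq Y$, then $M\setminus(P\cup Y)\subseteq F$. Hence $V=M\setminus(P\cup Y)$ in the marked column of the group of $X$, and the label there is $(X\cap P)\cup(Y\setminus P)$. This set lies in $Y$, and it is determined by $Y$ and the name. The name also determines the group, and so determines which labels are $\bot$. This proves (G2).

\medskip
{\bf\noindent Step 2: Count the columns and the names}

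The width is $(3m+1)|\cF|2^B$, which is at most $2^{cm+o(m)}$ for
\begin{equation}\label{eq:c}
c=h(\alpha)-H(\kappa,\zeta)-H(\alpha-\kappa,1-\alpha-\zeta)+(1-\alpha-\zeta).
\end{equation}
The subsets of $Y$ have at most $(3m+1)\sum_{P\in\cF}\binom{|P\cap Y|}{K}$ names. The average of this bound over all $y$-sets $Y$ is
\begin{equation}\label{eq:avg}
(3m+1)\,|\cF|\binom{K+Z}{K}\binom yK\Big/\binom mK .
\end{equation}
Let $\cY$ consist of the $y$-sets for which, for every $x$, the bound is at most $2(m+1)$ times its average. By Markov's inequality and a union bound over $x$, this family contains at least half of the $y$-sets.

We will always have $\kappa\le0.4$. Since $y\le3m/4+1$, the ratio $\binom yK/\binom mK$ is at most $2^{\gamma(\kappa)m+o(m)}$, where
\[
\gamma(\kappa)=H(\kappa,\tfrac34-\kappa)-h(\kappa),\qquad \gamma'(\kappa)=\log\frac{3/4-\kappa}{1-\kappa}.
\]
The function $\gamma$ is concave, with $\gamma(0.1)<-0.0441$, $-0.47<\gamma'(0.1)<-0.469$ and $\gamma'(0.2)<-0.47$. Therefore $\gamma(\kappa)+0.47\kappa$ attains its maximum in $[0.1,0.2]$, and this maximum is at most $0.0029+0.001\cdot0.1=0.003$. By \eqref{eq:avg}, the height is at most $2^{rm+o(m)}$ for
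\begin{equation}\label{eq:r}
r=h(\alpha)-H(\alpha-\kappa,1-\alpha-\zeta)+0.003-0.47\kappa ,
\end{equation}
or else it equals 1.

\medskip
{\bf\noindent Step 3: Choose the parameters}

It remains to choose $\kappa$ and $\zeta$, for each $\alpha$, so that $r,c\le0.3432$.

The choice $(\kappa,\zeta)=(t\alpha,t(1-\alpha))$ gives
\[
c=(1-t)(1-\alpha),\qquad r=t\,(h(\alpha)-0.47\alpha)+0.003 .
\]
For $\alpha\le0.12$ take $t=2/3$. Then $c\le1/3$, and $r<0.32$ because $h(\alpha)-0.47\alpha$ is increasing in this range. For $\alpha\ge1/2$ take $t=0.4$. Then $c\le0.3$ and $r\le0.309$.

For $0.12\le\alpha\le1/2$ we interpolate $\kappa$ and $\zeta$ linearly between consecutive rows of the following table. The entries for $r$, $c$ and $\eta$ are rounded up.
\begin{center}
\begin{tabular}{ccc|cc|c}
$\alpha$&$\kappa$&$\zeta$&$r$&$c$&$\eta$\\\hline
0.12&0.050&0.630&0.2664&0.2792&0.0110\\
0.20&0.070&0.520&0.3226&0.3225&0.0029\\
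0.25&0.085&0.450&0.3381&0.3371&0.0009\\
0.28&0.096&0.408&0.3415&0.3416&0.0004\\
0.30&0.102&0.384&0.3421&0.3428&0.0004\\
0.32&0.110&0.360&0.3423&0.3421&0.0008\\
0.35&0.120&0.328&0.3398&0.3396&0.0020\\
0.40&0.140&0.280&0.3327&0.3298&0.0076\\
0.50&0.200&0.200&0.3090&0.3000&
\end{tabular}
\end{center}
Here, if $\alpha_0$ is the value in a row and $\alpha_1$ is the value in the next row,
\[
\eta=\frac{(\alpha_1-\alpha_0)^2}{8\,\alpha_0(1-\alpha_0)\ln2}.
\]
On $[\alpha_0,\alpha_1]$ both $r-h(\alpha)$ and $c-h(\alpha)$ are convex in $\alpha$, since $H$ is concave. Also $h$ exceeds its chord by at most $\eta$, since $|h''(\alpha)|=1/(\alpha(1-\alpha)\ln2)$. Hence $r$ and $c$ exceed their larger endpoint values by at most $\eta$. On the eight intervals this gives the bounds
\[
0.3336,\quad0.3410,\quad0.3425,\quad0.3432,\quad0.3432,\quad0.3431,\quad0.3418,\quad0.3403,
\]
as required.
\end{proof}

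If a region has $\delta_i\ge1/4$, then after rounding its blocks satisfy $y_j\le3m_j/4+1$. Such a region may therefore use $(r_i,c_i)=(0.3432,0.3432)$.

\subsection{Sets of Arbitrary Size}

We can now prove Theorem~\ref{thm:main}. If $\delta\ge1/4$, a single region with the grid of Lemma~\ref{lem:third} gives $E=0.3432$.

Let $\delta<1/4$. For a parameter $t\in[0,1]$, the first two regions are
\[
w_1=\tfrac58t,\quad\delta_1=\tfrac1{12},\quad\text{grid (a)};\qquad
w_2=\tfrac38t,\quad\delta_2=0.31,\quad\text{grid (b)}.
\]
Together they have size $t$, and their absent fraction is $\delta_0=101/600$. We have $h(1/12)=0.41381\ldots$ and $h(0.31)=0.89317\ldots$. These two regions add $\frac38\cdot0.69\,t=0.25875\,t$ to the first sum in the maximum in \eqref{eq:E}, and $\frac58h(\frac1{12})\,t\le0.25875\,t$ to the second. Their total contribution to $E$ is thus at most
\[
\big(0.25875-\tfrac58h(\tfrac1{12})-\tfrac38h(0.31)\big)\,t\le-0.3348\,t .
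\]
The third region has size $1-t$. There are two cases.

If $\delta_0\le\delta<1/4$, take $\delta_3=1/4$ with the grid of Lemma~\ref{lem:third}, and choose $t$ so that $\delta=t\delta_0+(1-t)/4$. We have $h(1/4)-0.3432>0.468$. Moreover $0.06+1.63\,\delta_0<0.3348$ and $0.06+1.63/4<0.468$. Therefore, by \eqref{eq:legendre},
\begin{align*}
E&\le h(\delta)-0.3348\,t-0.468\,(1-t)\\
&\le h(\delta)-1.63\,\delta-0.06\ \le\ \log(1+2^{-1.63})-0.06\ <\ 0.34392 .
\end{align*}

If $\delta<\delta_0$, take $\delta_3=0$ with grid (a), which contributes nothing, and let $t=\delta/\delta_0$. Since $1.98\,\delta_0<0.3348$,
\[
E\le h(\delta)-1.98\,\delta\le\log(1+2^{-1.98})<0.33 .
\]

Hence \eqref{eq:size} holds with $E^*=0.34392$. For $q=2^{18}$ we have $6q/(q^2-1)<0.00003$, and the share size is at most $2^{(0.34395+o(1))n}=O(2^{0.344n})$. This proves Theorem~\ref{thm:main}, given Theorem~\ref{thm:grid}.

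\section{Shares from Agreement Grids}\label{sec:shares}

In this section we prove Theorem~\ref{thm:grid}. The names are hashed into rows, and the scheme has two layers. The first layer has a few values for each column, and they serve all rows. The second layer has a few values for each row, and in them all columns are added together.

\subsection{Rows, Tags and Polynomials}

Let $L=2m+1$. In block $j$ we have $T_j\le2^m$. Assign each name independently to one of $T_j$ \emph{rows} at random. For a given $Y_j\in\cY_j$, the probability that a given row receives more than $L$ names of subsets of $Y_j$ is at most $\binom{T_j}{L+1}T_j^{-L-1}\le1/(L+1)!\le2^{-L}$. There are at most $2^{2m}$ choices of the set and the row. We may thus fix an assignment for which this never happens.

There are at most $2^m$ names in a block, so we may regard them as elements of $\F_{2^m}$. The \emph{tag} of a name $\nu$ is $(1,\nu,\nu^2,\ldots,\nu^{L-1})$, written as a vector of $D=mL$ bits. Different names have different tags. By the Vandermonde determinant, any $L$ or fewer different tags are linearly independent over $\F_2$. We write $b(X_j)$ and $\tau(X_j)$ for the row and the tag of the name of $X_j\in\cX_j$.

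Let $\cJ$ be the family of all $J\subseteq[k]$ with $|J|<q$, including the empty set. For $z\in\{0,1\}^k$ put $z_J=\prod_{j\in J}z_j$ and $d=\sum_jz_j$. Then
\begin{equation}\label{eq:parity}
\sum_{J\in\cJ}z_J\ \text{ is odd if and only if }\ q\text{ divides }d .
\end{equation}
Indeed, the sum equals $\sum_{i<q}\binom di$. This is 1 for $d=0$. For $d\ge1$ it has the parity of $\binom{d-1}{q-1}$, which by Lucas' theorem is odd exactly when $q$ divides $d$. Next, let
\begin{equation}\label{eq:Q}
Q(d)=\prod_{i=1}^{q-1}(d-iq)=\sum_{J\in\cJ}c_Jz_J ,
\end{equation}
where the integers $c_J$ are obtained by expanding the product and using $z_j^2=z_j$. Since $k=q^2-1$, the zeros of $Q$ are exactly the multiples of $q$ in $\{1,\ldots,k\}$. Define $e$ by requiring that $Q(0)$ is an odd multiple of $2^{e-1}$. It depends only on $q$.

Let $\tau_1,\ldots,\tau_k$ be variables, each ranging over $\{0,1\}^D$. Let $\cP$ be the group of all functions of these variables, with values in $\mathbb{Z}/2^e\mathbb{Z}$, that are polynomials of degree at most $e$ in each $\tau_j$. An element of $\cP$ is described by $e(D+1)^{ek}$ bits. For $\theta\in\F_2$, let $\overline\theta\in\{0,1\}$ be the corresponding integer.

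\begin{lemma}\label{lem:lift}
If $\theta(\tau_1,\ldots,\tau_k)$ is a polynomial over $\F_2$ of degree at most one in each $\tau_j$, then $\overline\theta$, reduced modulo $2^e$, belongs to $\cP$.
\end{lemma}

\begin{proof}
Write $\theta$ as a sum of monomials $u_1,\ldots,u_N$, each with at most one variable from each block. Over the integers,
\[
\overline\theta=\tfrac12\Big(1-\prod_i(1-2u_i)\Big)=\sum_{\emptyset\ne I\subseteq[N]}(-2)^{|I|-1}\prod_{i\in I}u_i .
\]
The terms with $|I|>e$ vanish modulo $2^e$.
\end{proof}

\subsection{The Scheme}

From now on, a column $a=(a_1,\ldots,a_k)$ and a row $b=(b_1,\ldots,b_k)$ have one entry from each block, and a group is a product of groups of the blocks. There are $\prod_jC_j$ columns and $\prod_jT_j$ rows. For $W\subseteq[n]$ we put $W_j=W\cap M_j$. A subscript $J$ on $b$, $\tau$, $W$ or $X$ denotes the tuple of entries with $j\in J$. The entries $X_j$ always range over $\cX_j$. Define
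\[
z_j(X,a,W)=\begin{cases}0&\text{if }\ell_{X_j}(a_j)=W_j,\\1&\text{otherwise,}\end{cases}
\]
and let $z_J(X,a,W)$ and $d(X,a,W)$ be the corresponding product and sum. Note that $z_J(X,a,W)$ depends on $X$ and $W$ only through $X_J$ and $W_J$. The dealer proceeds in three steps.

\medskip
{\bf\noindent Step 1: Split the secret among the columns}

Choose a bit $s_a$ for each column, uniformly subject to the condition that the bits in every group add up to $\sigma$.

\medskip
{\bf\noindent Step 2: Distribute the first layer}

For every column $a$, every $J\in\cJ$, and all $b_J$ and $W_J$, choose an independent uniformly random multilinear form $R_{a,J,b_J,W_J}(\tau_J)$ over $\F_2$. It is linear in each $\tau_j$ with $j\in J$, and it is a random bit if $J$ is empty. For all $a$, $J$, $W_J$ and $X_J$, give the bit
\begin{equation}\label{eq:first}
R_{a,J,b(X_J),W_J}\big(\tau(X_J)\big)+s_a\,z_J(X,a,W)
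\end{equation}
to the set $\bigcup_{j\in J}X_j$. For later use define the polynomials over $\F_2$
\[
\theta_{a,b,W}(\tau)=\sum_{J\in\cJ}R_{a,J,b_J,W_J}(\tau_J).
\]

{\bf\noindent Step 3: Distribute the second layer}

Do the following independently for every row $b$. Choose masks $\mu_{b,J}\in\cP$, $J\in\cJ$, uniformly subject to $\sum_J\mu_{b,J}=0$. For each $J\in\cJ$ and each $X_J$ with $b(X_J)=b_J$, form
\begin{equation}\label{eq:A}
A_{b,J,X_J}(\tau)=c_J\sum_a\ \sum_{W\subseteq[n]}f(W)\,z_J(X,a,W)\,\overline{\theta_{a,b,W}(\tau)}\pmod{2^e}.
\end{equation}
This function lies in $\cP$ by Lemma~\ref{lem:lift}. With fresh randomness for each $(b,J,X_J)$, choose $G_1,\ldots,G_k\in\cP$ uniformly subject to
\begin{equation}\label{eq:split}
G_1+\cdots+G_k=A_{b,J,X_J}+\mu_{b,J}.
\end{equation}
Call $X'_j\in\cX_j$ \emph{eligible} for $(b,J,X_J)$ if $b(X'_j)=b_j$ and, in case $j\in J$, also $X'_j=X_j$. For every $j$ and every eligible $X'_j$, give to the set $X'_j$ the function obtained from $G_j$ by substituting $\tau_j=\tau(X'_j)$.

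\medskip
Step 2 gives out at most $2^k2^{2(q-1)m}\prod_jC_j$ bits. Step 3 gives out at most $k2^k2^{qm}\prod_jT_j$ polynomials, each of at most $e(D+1)^{ek}$ bits. A party receives at most one term of each. Since $k$ and $e$ depend only on $q$, and $D=m(2m+1)$, the share size is as stated in Theorem~\ref{thm:grid}.

\subsection{Correctness}

Let $X$ be authorized, with $X_j=X\cap M_j\in\cX_j$ for all $j$. Let $b$ and $\tau$ be its row and its tuple of tags. We abbreviate $\theta_{a,b,W}(\tau)$ to $\theta_{a,W}$.

By adding the bits \eqref{eq:first} over $J$ and using \eqref{eq:parity}, the set $X$ learns, for all $a$ and $W$,
\begin{equation}\label{eq:know}
\begin{cases}\theta_{a,W}+s_a&\text{if $q$ divides $d(X,a,W)$,}\\ \theta_{a,W}&\text{otherwise.}\end{cases}
\end{equation}
For each $J$, all its parts $X_j$ are eligible for $(b,J,X_J)$. So it can evaluate every $G_j$ in \eqref{eq:split} at $\tau$, and it learns $A_{b,J,X_J}(\tau)+\mu_{b,J}(\tau)$. In the sum over $J$ the masks cancel, and by \eqref{eq:Q} the result is
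\[
\sum_a\sum_Wf(W)\,Q\big(d(X,a,W)\big)\,\overline{\theta_{a,W}}\pmod{2^e}.
\]
The terms in which $d$ is a positive multiple of $q$ vanish. The terms in which $q$ does not divide $d$ are known from \eqref{eq:know} and can be subtracted.

It remains to consider $d=0$. By (G1), this occurs exactly when $a$ is in the group $\Gamma$ of $X$ and $W$ is the set $W(a)=\bigcup_j\ell_{X_j}(a_j)$. This set contains $X$, so $f(W(a))=1$. What is left is therefore
\[
Q(0)\sum_{a\in\Gamma}\overline{\theta_{a,W(a)}}\pmod{2^e}.
\]
As $Q(0)$ is an odd multiple of $2^{e-1}$, this determines $\sum_{a\in\Gamma}\theta_{a,W(a)}$ in $\F_2$. By \eqref{eq:know}, the set $X$ also knows each $\theta_{a,W(a)}+s_a$. Hence it obtains $\sum_{a\in\Gamma}s_a=\sigma$.

\subsection{Privacy}

Let $Y$ be unauthorized, with $Y_j=Y\cap M_j\in\cY_j$ for all $j$. We construct a bijection from the dealer's choices for one secret to the choices for the other secret, which preserves every value given to a subset of $Y$. The choices are uniformly distributed for either secret, so this proves privacy. Call a column $a$ \emph{marked} if $Y_j$ marks $a_j$ for every $j$.

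\medskip
{\it The secret.} Flip $s_a$ for every marked $a$. Each group contains exactly one marked column, so the new bits are a valid choice for the secret $\sigma+1$.

\medskip
{\it The first layer.} Let $N_j(b_j)$ be the set of tags of the sets $X_j\subseteq Y_j$ with $b(X_j)=b_j$. It has at most $L$ elements, so it is linearly independent. For marked $a$ and $X_j\subseteq Y_j$, condition (G2) says that $z_j(X,a,W)$ depends on $X_j$ only through its tag. Hence there is a linear form $\lambda_{j,a_j,b_j,W_j}$ over $\F_2$ with
\[
\lambda_{j,a_j,b_j,W_j}\big(\tau(X_j)\big)=z_j(X,a,W)\qquad\text{whenever }X_j\subseteq Y_j\text{ and }b(X_j)=b_j .
\]
For every marked $a$, add $\prod_{j\in J}\lambda_{j,a_j,b_j,W_j}(\tau_j)$ to each form $R_{a,J,b_J,W_J}$. If $X_j\subseteq Y_j$ for all $j\in J$, then the two terms of \eqref{eq:first} change by the same amount. So no bit given to a subset of $Y$ changes.

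\medskip
{\it The masks.} Fix a row $b$ and let $N=\prod_jN_j(b_j)$. For $\tau\in N$, choose $X=\bigcup_jX_j\subseteq Y$ with row $b$ and tags $\tau$. Write $\Delta$ for the change caused by the modifications made so far, and put
\[
\Delta_J(\tau)=\Delta A_{b,J,X_J}(\tau)=c_J\sum_{a\text{ marked}}\ \sum_Wf(W)\,z_J(X,a,W)\,\Delta\overline{\theta_{a,b,W}(\tau)} .
\]
Only marked columns appear. By (G2), therefore, $\Delta_J(\tau)$ does not depend on the choice of $X$. We claim that
\begin{equation}\label{eq:zero}
\sum_{J\in\cJ}\Delta_J(\tau)=\sum_{a\text{ marked}}\ \sum_Wf(W)\,Q\big(d(X,a,W)\big)\,\Delta\overline{\theta_{a,b,W}(\tau)}=0 .
\end{equation}
In fact, every term of the double sum is zero. The bit $\theta_{a,b,W}(\tau)$ changes by $\sum_Jz_J(X,a,W)$ modulo 2. By \eqref{eq:parity}, it does not change unless $q$ divides $d$. If $d$ is a positive multiple of $q$, then $Q(d)=0$. If $d=0$, then $W_j=\ell_{X_j}(a_j)\subseteq Y_j$ for all $j$ by (G2), so that $f(W)\le f(Y)=0$.

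For each $u\in N_j(b_j)$ there is a linear form over $\F_2$ that is 1 at $u$ and 0 on the rest of $N_j(b_j)$. Let $\chi_{j,u}(\tau_j)$ be its integer lift, which has degree at most $e$ modulo $2^e$ by Lemma~\ref{lem:lift}. Subtract from $\mu_{b,J}$ the function
\[
\sum_{(u_1,\ldots,u_k)\in N}\Delta_J(u_1,\ldots,u_k)\prod_j\chi_{j,u_j}(\tau_j)\ \in\ \cP .
\]
By \eqref{eq:zero}, the masks still add up to zero.

\medskip
{\it The second layer.} Fix $(b,J,X_J)$, and let $U\in\cP$ be the total change in the right side of \eqref{eq:split}. Let $N'_j\subseteq N_j(b_j)$ be the set of tags of the eligible subsets of $Y_j$. It may be empty. Every point of $\prod_jN'_j$ is the tuple of tags of a subset of $Y$ that has row $b$ and agrees with $X_J$ on the blocks in $J$. By the choice of the new masks, $U$ vanishes at all these points.

Define commuting operators $I_1,\ldots,I_k$ on $\cP$ by
\[
I_jG=\sum_{u\in N'_j}\chi_{j,u}(\tau_j)\,G|_{\tau_j=u}.
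\]
Since $U$ vanishes on $\prod_jN'_j$, we have $I_1\cdots I_kU=0$. Therefore
\[
U=\sum_{j=1}^kU_j,\qquad U_j=(1-I_j)I_1\cdots I_{j-1}U .
\]
Add $U_j$ to $G_j$ for every $j$. This restores \eqref{eq:split}. Substituting any $u\in N'_j$ for $\tau_j$ in $U_j$ gives the zero function. So no function given to a subset of $Y$ changes.

\medskip
Altogether, the bits $s_a$ and the forms $R$ are translated by fixed amounts. The masks and the functions $G_j$ are then translated by amounts that depend only on the forms $R$. Such a map is a bijection. This proves privacy, and completes the proofs of Theorems~\ref{thm:grid} and~\ref{thm:main}.

\medskip
{\it Remark:} The only nonlinear operation of the dealer is the passage from $\theta$ to $\overline\theta$ in \eqref{eq:A}. The modulus $2^e$ has two uses. It lets an authorized set read a parity from a sum over exponentially many columns. It also keeps \eqref{eq:A} of bounded degree in the tags, so that several names can share a row.

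\section{Conclusion}

Earlier schemes for general access structures saved either through conditional disclosure of secrets or through an additive split of the parties. We have shown that the two savings can be combined. Agreement grids yield a scheme whose size is governed by the larger of their total height and total width. Three explicit families of grids then reduce the exponent of general secret sharing from $0.496$ to $0.344$, for one-bit secrets and with perfect security.

This does not determine the optimal share size. In particular, it remains open whether shares of $2^{o(n)}$ bits always suffice. Our bound is asymptotic, its lower order factors are very large, and we do not claim that $0.344$ is the best exponent that Theorem~\ref{thm:grid} can give. One possible source of improvement is the asymmetry of that theorem. The height counts only the names that occur inside a single set $Y$, whereas the width counts all columns, including those that no superset of a given $X$ would mark. It would be interesting to know whether the width can be reduced in the same way.

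\end{document}
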